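\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\uq}{\mathsf{q}}
\newcommand{\intd}{\,\mathrm{d}}
\newcommand{\ce}[2]{\mathbb{E}({#1}\vert{#2})}
\newcommand{\sn}[1]{\vert\!\vert\!\vert{#1}\vert\!\vert\!\vert}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\sY}{\mathscr{Y}}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\bC}{\mathbf{C}}
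\newcommand{\bR}{\mathbf{R}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator*{\clim}{C-lim}
\DeclareMathOperator{\ip}{IP}
\DeclareMathOperator{\aip}{AIP}

\title[Multiple recurrence for commuting actions]{Polynomial multiple recurrence for commuting actions of rings of integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove multiple recurrence along jointly intersective polynomials over the ring of integers of a number field when each polynomial has its own action and the actions are only assumed to commute. Bergelson and Robertson treated a single action. Over $\Z$ the result settles the conjecture of Bergelson, Leibman and Lesigne on the configurations $x, x+p_1(n)v_1,\dots,x+p_k(n)v_k$, which was open even for three equal polynomials.
\end{abstract}

\maketitle

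\section{Introduction}

Let $T_1,\dots,T_k$ be commuting measure-preserving actions of $\Z$ on a probability space $(X,\sB,\mu)$ and suppose $\mu(B)>0$. By the polynomial Szemer\'edi theorem \cite{BL96}, the set
\begin{equation}\label{eq:returns}
\{n\in\Z:\mu(B\cap T_1^{p_1(n)}B\cap\cdots\cap T_k^{p_k(n)}B)>0\}
\end{equation}
has positive lower density when $p_1,\dots,p_k\in\Z[x]$ vanish at zero. For other polynomials, finite rotations show that a common root modulo every positive integer is needed. Bergelson, Leibman and Lesigne \cite{BLL} proved that nothing more is needed when $T_1=\cdots=T_k$, and conjectured the same for commuting actions; see also \cite[Problem~38]{Kuc}.

Frantzikinakis and Kuca confirmed the conjecture for linearly independent polynomials \cite{FKu1} and for $k=2$ \cite{FKu2}. Recently Frantzikinakis and Sclosa \cite{FS}, who call it the Joint Intersectivity Conjecture, proved it for pairwise independent polynomials. They point out that the case $k=3$, $p_1=p_2=p_3$ remained open. In another direction, Bergelson and Robertson \cite{BR} extended \cite{BLL} to a single action of a ring of integers. Our theorem contains all of these recurrence statements. It uses the following terminology, in which $L$ is a number field and $\OO$ is its ring of integers.

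\begin{definition}
Polynomials $p_1,\dots,p_k\in L[x_1,\dots,x_d]$ mapping $\OO^d$ into $\OO$ are \emph{jointly intersective} if for each integer $N\ge1$ some $n\in\OO^d$ has $p_i(n)\in N\OO$ for all $i$.
\end{definition}

\begin{definition}
A subset of an abelian group is $\ip^*$ if it meets the set of finite sums of every infinite sequence. It is $\aip^*$ if it can be obtained from an $\ip^*$ set by deleting a set of upper Banach density zero. Translates of such sets are called $\ip^*_+$ and $\aip^*_+$ respectively. We write $\clim_n a(n)$ for the common limit, when there is one, of the averages of $a$ along all F\o lner sequences.
\end{definition}

\begin{theorem}\label{thm:main}
Let $p_1,\dots,p_k$ be jointly intersective and let $T_1,\dots,T_k$ be commuting measure-preserving actions of the additive group of $\OO$ on a probability space $(X,\sB,\mu)$. Given $B\in\sB$ with $\mu(B)>0$, put
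\[
a(n)=\mu(B\cap T_1^{p_1(n)}B\cap\cdots\cap T_k^{p_k(n)}B)\qquad(n\in\OO^d).
\]
Then $\clim_n a(n)>0$. Moreover $\{n:a(n)\ge c\}$ is $\aip^*_+$ for some $c>0$, and $\{n:a(n)>0\}$ is $\ip^*_+$.
\end{theorem}

The main theorem of \cite{BR} is the $\aip^*_+$ assertion when the actions are equal and ergodic. The case $L=\mathbb{Q}$, $d=1$ is the conjecture about \eqref{eq:returns}. Furstenberg's correspondence principle gives the combinatorial form.

\begin{corollary}
Let $E\subset\OO^m$ have positive upper Banach density, let $v_1,\dots,v_k\in\OO^m$, and let $p_1,\dots,p_k$ be jointly intersective. For an $\ip^*_+$ set of $n\in\OO^d$, the set $E$ contains a configuration $x,x+p_1(n)v_1,\dots,x+p_k(n)v_k$.
\end{corollary}

Along the way we obtain a limit formula for equal iterates. Over $\Z$, formulas of this kind were known for powers of one transformation \cite{Fra} and for two commuting transformations \cite{FKu2}.

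\begin{theorem}\label{thm:formula}
Let $P\in\OO[x_1,\dots,x_d]$ be non-constant and let $T_1,\dots,T_k$ be commuting measure-preserving actions of $\OO$. For bounded $f_0,\dots,f_k$ put $c(u)=\int f_0\cdot T_1^uf_1\cdots T_k^uf_k\intd\mu$. Then
\[
\clim_n c(P(n))=\lim_{N\to\infty}\clim_{n,u}c(P(n)+N!\,u).
\]
\end{theorem}

The broadest conjecture in \cite{BLL} allows arbitrary jointly intersective maps $\Z^d\to\Z^m$ in place of $p_i(n)v_i$. We do not prove that statement. Nor do we decide whether $\{n:a(n)\ge c\}$ is $\ip^*_+$.

The proof of Theorem~\ref{thm:main} has three steps. The first, which contains the main new idea, identifies a seminorm controlling the averages. We show that if a polynomial correlation has non-zero mean, then each proper subproduct of its terms has a non-negligible box seminorm in the directions separating it from the other terms (Theorem~\ref{thm:cut}). This permits an induction on the number of equal polynomials. The second step is recurrence for sets in the Host--Kra factors of the individual actions. For $L=\mathbb{Q}$ and $d=1$ this is due to \cite{FS}; we follow their strategy with different proofs of the ingredients. The third step combines the first two by the infinitary removal argument of Tao \cite{Tao} and Austin \cite{Aus}.

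Sections~\ref{sec:prelim} and \ref{sec:box} concern nilsequences and box seminorms. The first step occupies Sections~\ref{sec:poly} and \ref{sec:char}, the second Section~\ref{sec:nilrec}, and the third Section~\ref{sec:rec}.

\section{Preliminaries}\label{sec:prelim}

All functions are real-valued. A \emph{system} is a measure-preserving action $T$ of a finitely generated free abelian group $\Gamma$ on a standard probability space $(X,\sB,\mu)$. Passing to the symbolic model generated by the given sets or functions shows that standard spaces suffice for our theorems. A \emph{factor} is an invariant sub-$\sigma$-algebra, taken modulo null sets, and $T^\gamma f=f\circ T^\gamma$. Polynomial maps between free abelian groups have integer coefficients. A bounded sequence $a$ is \emph{null} if $\clim|a|=0$.

A \emph{polynomial product} is a finite product of terms $T^{q(n)}f$ with $f$ bounded and $q:\Z^D\to\Gamma$ polynomial. Every polynomial product has a $\clim$ in $L^2$ \cite{Wal,ZK}. A $\clim$ in several variables can be evaluated one variable at a time when the inner limits exist \cite[Lemma~1.1]{BL15}, and it is unaffected by precomposition with a surjective homomorphism. We use these facts without comment. For any countable family $(q_i)_{i\in I}$ of polynomial maps they yield a probability measure $\lambda$ on $X^I$ with
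\begin{equation}\label{eq:joining}
\int\prod_{i\in F}f_i(x_i)\intd\lambda=\clim_n\int\prod_{i\in F}T^{q_i(n)}f_i\intd\mu
\end{equation}
for finite $F\subset I$ and bounded $f_i$. Indeed, take $X$ compact metric and form a weak limit; the formula extends beyond continuous functions because every marginal is $\mu$.

A \emph{basic nilsequence} on $\Z^D$ is a sequence $F(a^nx)$, where $F$ is continuous on a nilmanifold $G/\Lambda$, $x\in G/\Lambda$, and $n\mapsto a^n$ is a homomorphism into $G$. A \emph{nilsequence} is a uniform limit of basic ones. We rely on the following results.
\begin{enumerate}
\item[(N1)] Nilsequences form a translation-invariant algebra, and their compositions with polynomial maps are nilsequences. The closure of $\{a^nx\}$ is a sub-nilmanifold on which the action is minimal, distal and uniquely ergodic. So every nilsequence has a $\clim$, which is positive if the sequence is non-negative and not identically zero \cite{Lei05}.
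\item[(N2)] The sums of a nilsequence and a null sequence form a uniformly closed space. It contains $\int\psi_x\intd\nu(x)$ whenever $\nu$ is a probability measure and the $\psi_x$ are uniformly bounded nilsequences with each $\psi_x(n)$ measurable in $x$ \cite{Lei15}. The nilsequence in such a sum is unique by (N1), and we call it the \emph{nil part}.
\item[(N3)] If $q:\Z^D\to\Z^M$ is a polynomial map with a zero modulo every positive integer, and $\psi$ is a nilsequence on $\Z^M$, then $\psi(0)$ is in the closure of $\psi(q(\Z^D))$ \cite[Sections~2 and~4]{BLL}.
\end{enumerate}

Given $u_1,\dots,u_r$, write $u_\alpha=\sum_{i\in\alpha}u_i$, where $\alpha$ ranges over the non-empty subsets of $\{1,\dots,r\}$. The next lemma is a form of the $\ip_r^*$ recurrence of \cite{BL18}.

\begin{lemma}\label{lem:ipr}
For every nilsequence $\psi$ and $\epsilon>0$ there is $r$ such that $\min_\alpha|\psi(n+u_\alpha)-\psi(n)|\le\epsilon$ for all $n,u_1,\dots,u_r$.
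\end{lemma}
\begin{proof}
We may assume $\psi(n)=F(a^nx)$ with $G$ of step $s$. The $(s+1)$-dimensional cubes of $G/\Lambda$ form a compact set, which includes the constant cubes, and any vertex of such a cube is determined by the others \cite[Chapter~12]{HK}. So if all vertices but one lie in a sufficiently small set, then $F$ varies by at most $\epsilon$ on the cube. Partition $G/\Lambda$ into finitely many such sets and color $\alpha$ by the cell of $a^{n+u_\alpha}x$. For large $r$ the finite unions theorem gives disjoint $\alpha_1,\dots,\alpha_{s+1}$ whose non-empty unions share a color. The corresponding points form a cube together with $a^nx$.
\end{proof}

Say that $\psi$ is \emph{$r$-recurrent} if this holds with $\epsilon=1/2$. By the lemma and (N1), the nil part $\psi$ of a sequence $b$ satisfies
\begin{equation}\label{eq:borel}
\psi(n)=\inf\Big\{t\in\mathbb{Q}:\clim_{u_1,\dots,u_r}\prod_\alpha(t-b(n+u_\alpha))_+>0\text{ for all }r\Big\},
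\end{equation}
since replacing $b$ by $\psi$ does not change these limits. Thus $\psi$ is a Borel function of $b$. For an ultrafilter $\uq$ on $\Z^D$, write $\psi(\uq)=\lim_{n\to\uq}\psi(n)$.

\begin{lemma}\label{lem:integral}
Let $\psi_x\ge0$ and $\nu$ be as in \textup{(N2)}, and let $\Psi$ be the nil part of $\int\psi_x\intd\nu$. Suppose that $\psi_x$ is $r$-recurrent and $\psi_x(\uq)=1$ for all $x$ in a measurable set $A$. Then $\Psi(\uq)\ge2^{-r-1}\nu(A)$.
\end{lemma}
\begin{proof}
Put $\psi^*(u)=\lim_{n\to\uq}\psi(n+u)$. For basic $\psi$ this moves the base point within its orbit closure. Hence $\psi\mapsto\psi^*$ is an endomorphism of the algebra of nilsequences that preserves $\clim$. Fix $t>\Psi(\uq)\ge0$. By (N1) some multiple $H(u)$ of $\prod_\alpha(t-\Psi^*(u_\alpha))_+$ has mean one. The linear functional
\[
\ell(\psi)=\clim_{u_1,\dots,u_r}H(u)\sum_\alpha\psi^*(u_\alpha)
\]
is bounded for the norm $(\clim\psi^2)^{1/2}$. By the Riesz representation theorem there are nilsequences $v_j$ with $\clim\psi v_j\to\ell(\psi)$ uniformly on bounded sets of $\psi$. Dominated convergence gives $\int(\clim\psi_xv_j)\intd\nu=\clim\Psi v_j$. Therefore $\ell(\psi_x)$ is measurable in $x$ and $\int\ell(\psi_x)\intd\nu=\ell(\Psi)\le2^rt$. But $\ell(\psi_x)\ge0$ for all $x$, and $\ell(\psi_x)\ge1/2$ on $A$.
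\end{proof}

\begin{lemma}\label{lem:separable}
A set of nilsequences that is separable for the metric $\rho(\psi,\psi')=\clim|\psi-\psi'|$ is separable for the uniform norm.
\end{lemma}
\begin{proof}
Let $\mathcal{A}$ be the closed invariant unital algebra generated by a countable $\rho$-dense subset. We show that every $\psi$ in the given set belongs to $\mathcal{A}$. Adjoin the translates of $\psi$ to get $\mathcal{A}'$, and let $Y'\to Y$ be the induced map of spectra. These systems are minimal, distal and uniquely ergodic by (N1). The map is a measure-theoretic isomorphism because $\mathcal{A}$ is $\rho$-dense in $\mathcal{A}'$. So every invariant probability measure on $Y'\times_YY'$ lives on the diagonal, and any two points in a fiber are proximal. Distality forces $Y'=Y$.
\end{proof}

Let $P\in L[x_1,\dots,x_d]$ be non-constant. The induced map $(L\otimes\R)^d\to L\otimes\R$ is a submersion at any point of $L^d$ where a partial derivative is non-zero. Consequently
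\begin{equation}\label{eq:dominant}
R\circ P\text{ is non-constant for every non-constant real polynomial $R$ on }L\otimes\R.
\end{equation}
This lets us extend an argument from \cite{Fra}.

\begin{lemma}\label{lem:equi}
The identity in Theorem~\ref{thm:formula} holds when $c$ is a nilsequence on $\OO$.
\end{lemma}
\begin{proof}
Assume $c(u)=F(a^ux)$. Choose an integer $Q\ge1$ such that $Q\OO$ preserves each connected component $Y$ of the orbit closure. Every finite-index subgroup of $Q\OO$ acts minimally on $Y$. Splitting $n$ into classes modulo $Q$, it suffices to show that $a^{QP'(n)}y$ is well distributed in $Y$ for every $y\in Y$ and every non-constant polynomial $P'$ over $\OO$.

By \cite{Lei05} it is enough to check this on the torus obtained from $Y=G/\Lambda$ by dividing by $[G^\circ,G^\circ]$, where the action is unipotent affine \cite{FKr}. A non-trivial character of this torus has the value $\exp(2\pi i\theta(u))$ at $a^{Qu}y$, for a real polynomial $\theta$. By minimality $\theta-\theta(0)$ does not have all its coefficients rational. Write it as $R_0+\sum_{j\ge1}\theta_jR_j$, with $R_j$ rational polynomials, $R_1$ non-constant, and $1,\theta_1,\theta_2,\dots$ rationally independent. By \eqref{eq:dominant} some non-constant term of $\theta\circ P'$ has an irrational coefficient, and Weyl's theorem applies.
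\end{proof}

\section{Box seminorms for commuting actions}\label{sec:box}

Let $\bV=(V_1,\dots,V_s)$ be a non-empty list of subgroups of $\Gamma$ and put $|\bV|=s$. Commas denote concatenation of lists, and $W^s$ is the list of $s$ copies of $W$. Define $\mu^\bV$ on $X^\bV=X^{\{0,1\}^s}$ by
\[
\int\bigotimes_\omega f_\omega\intd\mu^\bV=\clim_{v\in V_1\times\cdots\times V_s}\int\prod_\omega T^{\omega\cdot v}f_\omega\intd\mu.
\]
Unless stated otherwise, $\Gamma$ acts diagonally on $X^\bV$. Put $f^\bV=\bigotimes_\omega f$ and $\sn{f}_\bV=(\int f^\bV\intd\mu^\bV)^{1/2^s}$. A \emph{dual function} for $\bV$ is a limit $\clim_v\prod_{\omega\ne0}T^{\omega\cdot v}f_\omega$ whose \emph{entries} $f_\omega$ are bounded by $1$. Let $\sI_U$ be the factor of $U$-invariant sets. The following properties are standard; see \cite{Host,TZ,DFKS}.
\begin{enumerate}
\item[(B1)] $\sn{\cdot}_\bV$ is a seminorm that does not depend on the order of $\bV$, and $|\int\bigotimes f_\omega\intd\mu^\bV|\le\prod\sn{f_\omega}_\bV$.
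\item[(B2)] $\sn{f}_U=\|\ce{f}{\sI_U}\|_2$ and $\sn{f}_{\bV,\bU}^{2^s}=\sn{f^\bV}_\bU$. Hence the seminorm does not decrease when a subgroup is appended or shrunk. On $X\times X$ one has $\sn{f\otimes f}_\bV\le\sn{f}_{\bV,U}^2$.
\item[(B3)] $\sn{f}_{\bV,U}^{2^{s+1}}=\clim_{u\in U}\sn{f\cdot T^uf}_\bV^{2^s}$. So in a list of length at least two, passing to finite-index subgroups increases the seminorm by at most a constant factor.
\item[(B4)] A product of dual functions for $\bV$ is an $L^2$ limit of convex combinations of such functions. Their closed span is $L^2(\sZ_\bV)$ for a factor $\sZ_\bV$, and $\sn{f}_\bV=0$ if and only if $\ce{f}{\sZ_\bV}=0$.
\item[(B5)] For any factor $\sY$, the conditional expectations on $\sY$ and $\sZ_\bV$ commute. The dual functions with $\sY$-measurable entries span a dense subspace of $L^2(\sY\cap\sZ_\bV)$.
\end{enumerate}
For (B5), apply (B4) both in $\sY$ and in $\sB$.

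If $D$ is a dual function for $(\bR,U)$, call its entry $g$ at $(0,\dots,0,1)$ the \emph{leading entry}. Averaging over $U$ last gives
\begin{equation}\label{eq:dual}
D=\clim_{u\in U}T^ug\cdot D_u,
\end{equation}
where each $D_u$ is a dual function for $\bR$.

\begin{lemma}\label{lem:peel}
Let $\bR$ be non-empty. For $1\le i\le t$ let $D_i$ be a dual function for $(\bR,U_i)$ with leading entry $g_i$. For every bounded $g$,
\[
\Big|\int g\prod_iD_i\intd\mu\Big|^{2^{|\bR|}}\le\int g^\bR\prod_i\ce{g_i^\bR}{\sI_{U_i}}\intd\mu^\bR.
\]
\end{lemma}
\begin{proof}
Expand each $D_i$ by \eqref{eq:dual}. By (B1), (B4) and Jensen's inequality, the left side is at most $\clim_{u_1,\dots,u_t}\sn{g\prod_iT^{u_i}g_i}_\bR^{2^{|\bR|}}$. This equals the right side by the mean ergodic theorem.
\end{proof}

A first consequence is a relative form of the concatenation theorem of Tao and Ziegler \cite{TZ}; compare \cite{DKKST}. Write $\bV+\bV'$ for the list of all sums of a member of $\bV$ and a member of $\bV'$.

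\begin{proposition}\label{prop:concat}
If $\bR$ is non-empty then $\sZ_{\bR,\bV}\cap\sZ_{\bR,\bV'}\subset\sZ_{\bR,\bV+\bV'}$.
\end{proposition}
\begin{proof}
First let $\bV=(U)$ and $\bV'=(U')$. The right side is contained in the left, so it suffices to show that $\sn{f}_{\bR,U+U'}>0$ for every non-zero $f$ with $|f|\le1$ that is measurable for the left side. The dual function $D$ for $(\bR,U)$ with all entries $f$ has $\int fD\intd\mu>0$. Hence $\int DD'\intd\mu\ne0$ for some dual function $D'$ for $(\bR,U')$. By Lemma~\ref{lem:peel}, $\ce{f^\bR}{\sI_U}$ correlates with a $U'$-invariant function. Thus $\ce{f^\bR}{\sI_{U+U'}}\ne0$, as required.

Next let $\bV'=(U')$ with $\bV$ arbitrary. Replace the members $V$ of $\bV$ by $V+U'$ one at a time, each time applying the first case with the other members moved into $\bR$. This is allowed because enlarging $\bR$ enlarges $\sZ_{\bR,U'}$. In general, replace the members $U'$ of $\bV'$ by $\bV+(U')$ one at a time in the same way.
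\end{proof}

For $\Z$-actions the next fact is used in \cite{CFH}.

\begin{lemma}\label{lem:dualnil}
If $D$ is a dual function for $W^s$, then $u\mapsto D(T^ux)$ is a nilsequence on $W$ for almost every $x$.
\end{lemma}
\begin{proof}
The nilsequences form a Borel subset of $\R^W$, since countably many nilmanifolds suffice to produce them. So by the ergodic decomposition we may assume that $\Gamma=W$ acts ergodically. Then $\sZ_{W^s}$ is an inverse limit of nilrotations \cite[Theorem~4.10.1]{Gri}. By (B1) we may take the entries of $D$ to be $\sZ_{W^s}$-measurable. By ergodicity, changing an entry by $\epsilon$ in $L^1$ changes $D$ by at most $\epsilon$ in $L^\infty$. It remains to treat continuous entries on an ergodic nilrotation $X$. Here unique ergodicity shows that $\mu^{W^s}$ is the limit distribution of a single orbit $(t,v)\mapsto(T^{t+\omega\cdot v}x)_\omega$, so it is Haar measure on a sub-nilmanifold. The zeroth coordinate maps this sub-nilmanifold equivariantly onto $X$. Now $D$ is the integral of a continuous function over the fibers of a map of homogeneous spaces, and so has a continuous version.
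\end{proof}

\section{Seminorm estimates for polynomial averages}\label{sec:poly}

For a polynomial map $q:\Z^D\to\Gamma$, let $V(q)$ be the group generated by all $q(n)-q(n')$. A subgroup $U$ is \emph{saturated} if $\Gamma/U$ is torsion-free. We start from a weak form of a theorem of Donoso, Ferr\'e Moragues, Koutsogiannis and Sun.

\begin{theorem}[{\cite[Theorem~2.5]{DFKS}}]\label{thm:pet}
For non-constant polynomial maps $q_1,\dots,q_k:\Z^D\to\Gamma$ there is a list $\bU$ of non-zero saturated subgroups such that, in every system, $\clim_n\prod_jT^{q_j(n)}f_j$ is $\sZ_\bU$-measurable for all bounded $f_j$.
\end{theorem}

The cited result says that an average along non-constant polynomials with non-constant differences vanishes if one of its functions has a certain such seminorm equal to zero. To obtain our form, merge the $q_j$ that differ by constants, integrate against a function $f_0$, and compose with $T^{-q_1(n)}$.

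To gain control of the subgroups, we use PET induction \cite{Ber} to eliminate some terms while keeping every copy of the others.

\begin{lemma}\label{lem:elim}
Let $q_1,\dots,q_k:\Z^D\to\Gamma$ be polynomial maps. There are $t\ge1$ and polynomial maps $Q_\omega(n,h)$, for $\omega\in\{0,1\}^t$ and $h\in(\Z^D)^t$, with $Q_0=0$ and the following properties.
\begin{enumerate}
\item[(a)] For each $l\le t$ there is $j$ such that $Q_\omega(n,h)=q_j(n)-q_j(n+h_l)$ whenever $\omega_l=1$ and $h_{l'}=0$ for all $l'\ne l$.
\item[(b)] If $G$ is a polynomial product and $\clim_n\int G(n)\prod_jT^{q_j(n)}f_j\intd\mu\ne0$, then
\[
\clim_{n,h}\int\prod_\omega T^{Q_\omega(n,h)}G(n+\omega\cdot h)\intd\mu>0.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose $\clim_{n,\bar h}\int H(n)\cdot T^{r(n)}F\intd\mu\ne0$. Here $H$ and $F$ are polynomial products, $r$ is a polynomial map, all three may depend on earlier variables $\bar h$, and $F$ does not depend on $n$. By Cauchy--Schwarz, $\clim_{\bar h}\|\clim_nT^{-r(n)}H(n)\|_2^2>0$. Expanding the square gives
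\begin{equation}\label{eq:step}
\clim_{n,\bar h,h}\int H(n)\cdot T^{r(n)-r(n+h)}H(n+h)\intd\mu>0.
\end{equation}

We repeat this step. Let $\mathcal{F}$ be the current family of exponents of copies of the $f_j$, and let $r\in\mathcal{F}$ be a pivot, initially $q_1$. The term $T^{r(n)}F$ collects those copies whose exponents differ from $r$ by a polynomial independent of $n$. The next family consists of $r'(n)$ and $r(n)+(r'-r)(n+h)$ for the remaining $r'\in\mathcal{F}$. If any remain, take as the next pivot one of them, $r_1$, for which $\delta=\deg_n(r_1-r)$ is least.

In each positive degree, count the distinct leading homogeneous parts in $n$ of the differences between members of the family and the pivot. A step leaves the counts in degrees above $\delta$ unchanged and lowers the count in degree $\delta$ by one. So after finitely many steps, say $t$, no copy of any $f_j$ is left. This is (b), where step $l$ with pivot $r$ replaces $Q_\omega$ by
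\[
Q_{\omega0}=Q_\omega,\qquad Q_{\omega1}(n)=r(n)-r(n+h_l)+Q_\omega(n+h_l).
\]
When $h_1=\cdots=h_{l-1}=0$, every member of the $l$th family becomes one of the $q_j$ and the earlier $Q_\omega$ vanish. Later steps with $h_{l'}=0$ change nothing. This gives (a).
\end{proof}

The next theorem extends the seminorm smoothing of Frantzikinakis and Kuca \cite{FKu1}, from which we take the idea of enlarging one subgroup at a time.

\begin{theorem}\label{thm:span}
For non-constant polynomial maps $q_1,\dots,q_k:\Z^D\to\Gamma$ there is $s$ such that, in every system, $\sn{f_0}_{V(q_1)^s,\dots,V(q_k)^s}=0$ implies
\begin{equation}\label{eq:mean}
\clim_n\int f_0\prod_jT^{q_j(n)}f_j\intd\mu=0.
\end{equation}
\end{theorem}
\begin{proof}
Say that $\bV$ \emph{controls} if $\sn{f_0}_\bV=0$ always implies \eqref{eq:mean}. The list $(\Gamma,\{0\})$ controls, since its seminorm dominates the $L^2$ norm. Suppose $(\bR,U)$ controls, where $\bR$ is non-empty and $U$ is saturated and contains no $V(q_j)$. By Lemma~\ref{lem:elim}(a), each $Q_\omega$ with $\omega\ne0$ is non-constant modulo $U$. Theorem~\ref{thm:pet}, applied to these maps into $\Gamma/U$, gives a list $\bU$ of saturated subgroups of $\Gamma$ strictly containing $U$. We claim that $(\bR,\bU)$ controls.

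Suppose \eqref{eq:mean} fails. It still fails with $g=\ce{f_0}{\sZ_{\bR,U}}$ in place of $f_0$. Lemma~\ref{lem:elim}(b) with $G=g$ gives
\[
\clim_{n,h}\int g\prod_{\omega\ne0}T^{Q_\omega(n,h)}g\intd\mu\ne0.
\]
Every function here is $\sZ_{\bR,U}$-measurable. By (B4) we can replace the copies of $g$ with $\omega\ne0$, one at a time, by dual functions for $(\bR,U)$ while keeping the limit non-zero. If $g_\omega$ are their leading entries, Lemma~\ref{lem:peel} yields
\[
\int g^\bR\cdot\clim_{n,h}\prod_{\omega\ne0}T^{Q_\omega(n,h)}\ce{g_\omega^\bR}{\sI_U}\intd\mu^\bR>0.
\]
The inner limit is taken in a $\Gamma/U$-system, so it is $\sZ_\bU$-measurable. Therefore $\sn{g}_{\bR,\bU}>0$, and $\sn{f_0}_{\bR,\bU}>0$ by (B5). This proves the claim.

The claim replaces one subgroup by finitely many of larger rank, so it can be applied only finitely often. We end with a controlling list in which every member contains some $V(q_j)$. Now use (B2).
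\end{proof}

We can now replace the single function $f_0$ by any group of terms.

\begin{theorem}\label{thm:cut}
Let $q_0,\dots,q_k:\Z^D\to\Gamma$ be polynomial maps. Let $e$ be a non-empty proper subset of $\{0,\dots,k\}$ such that $q_i-q_j$ is non-constant for all $i\in e$ and $j\notin e$. There is a list $\bV$, whose members are among the groups $V(q_i-q_j)$ with $i\in e$ and $j\notin e$, such that in every system
\[
\clim_n\int\prod_{i=0}^kT^{q_i(n)}f_i\intd\mu\ne0\quad\Longrightarrow\quad\clim_n\sn{\textstyle\prod_{i\in e}T^{q_i(n)}f_i}_\bV^{2^{|\bV|}}>0.
\]
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:elim} to the $q_j$ with $j\notin e$, taking $G(n)=\prod_{i\in e}T^{q_i(n)}f_i$. With $Q_{\omega,i}(n,h)=Q_\omega(n,h)+q_i(n+\omega\cdot h)$ we get
\begin{equation}\label{eq:cut}
\clim_h\clim_n\int G(n)\prod_{\omega\ne0}\prod_{i\in e}T^{Q_{\omega,i}(n,h)}f_i\intd\mu>0.
\end{equation}
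Let $\Pi$ be the group of polynomial maps $\Z^D\to\Gamma$ whose degree is at most the largest degree occurring here. Let $\lambda$ be the measure \eqref{eq:joining} on $X^\Pi$. The shift action $S$ of $\Pi$ preserves $\lambda$. View each $f_i$ as a function of the coordinate $0\in\Pi$, and put $\tilde G=\prod_{i\in e}S^{q_i}f_i$. Then \eqref{eq:cut} reads
\[
\clim_h\int\tilde G\prod_{\omega\ne0}\prod_{i\in e}S^{Q_{\omega,i}(\cdot,h)}f_i\intd\lambda>0.
\]
Let $\tilde V_{ij}\subset\Pi$ be the non-zero group generated by the maps $(q_i-q_j)(\cdot+m)-(q_i-q_j)$ with $m\in\Z^D$. By Lemma~\ref{lem:elim}(a), the group $V(h\mapsto Q_{\omega,i}(\cdot,h))$ contains $\tilde V_{ij}$ for some $j\notin e$. Theorem~\ref{thm:span} for $S$ now gives a list $\tilde\bV$ of such groups, depending only on the polynomials, with
\[
0<\sn{\tilde G}_{\tilde\bV}^{2^{|\tilde\bV|}}=\clim_v\clim_n\int\prod_\omega T^{\omega\cdot v(n)}G(n)\intd\mu.
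\]
Exchange the two limits. For every $n$, evaluation at $n$ maps $\tilde V_{ij}$ onto $V(q_i-q_j)$. So the inner limit is now $\sn{G(n)}_\bV^{2^{|\bV|}}$ for the corresponding list $\bV$.
\end{proof}

\section{Characteristic factors}\label{sec:char}

From now on $T_1,\dots,T_k$ are commuting actions of $\OO$, viewed as one action of $\Gamma=\OO^k$. Let $\iota_i:\OO\to\Gamma$ be the $i$th inclusion, and put
\[
W_i=\iota_i(\OO),\qquad W_{ij}=(\iota_i-\iota_j)(\OO),\qquad\sN_i=\bigvee_s\sZ_{W_i^s}.
\]
Call non-constant polynomials $p_1,\dots,p_k\in\OO[x_1,\dots,x_d]$ a \emph{reduced family} if, for all $i,j$, either $p_i=p_j$ or $1,p_i,p_j$ are linearly independent over $L$. Equality of polynomials divides $\{1,\dots,k\}$ into \emph{classes}. The goal of this section is the following theorem about the sequence
\begin{equation}\label{eq:corr}
n\mapsto\int f_0\cdot T_1^{p_1(n)}f_1\cdots T_k^{p_k(n)}f_k\intd\mu.
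\end{equation}

\begin{theorem}\label{thm:control}
Let $p_1,\dots,p_k$ be reduced, let $C$ be the class of $j$, and put $\bR=(W_{ji})_{i\in C\setminus\{j\}}$. If $\sn{f_j}_{\bR,W_j^s}=0$ for all $s$, then \eqref{eq:corr} is null.
\end{theorem}

What matters is that each $W_{ji}$ occurs only once. Let $S(t)$ be the assertion of the theorem for $|C|\le t$, with $k$ and $d$ arbitrary. We first draw consequences from $S(t)$ and then use them to prove $S(t+1)$.

Fix the partition into classes. A \emph{face} is a non-empty subset $e$ of a class. Let $\sI_e$ be the factor of sets invariant under $W_{ij}$ for all $i,j\in e$. The actions $T_j$ with $j\in e$ agree on $\sI_e$; we write $T_e$ for this action and $p_e$ for the common polynomial. By (B5) the factor
\[
\sG_e=(\sI_e\cap\sN_j)\vee\bigvee_{e'\supsetneq e}\sI_{e'},
\]
where $e'$ runs over faces, is the same for all $j\in e$. The next construction is Host's \cite{Host}; related extensions appear in \cite{Len,FKu2}.

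\begin{proposition}\label{prop:ext}
Every system has an extension with the following property. If $e$ is a face in the class $C$, $j\in e$, and $f\in L^\infty(\sI_e)$ has $\ce{f}{\sG_e}=0$, then $\sn{f}_{\bV,W_j^s}=0$ for all $s$, where $\bV=(W_{ji})_{i\in C\setminus e}$.
\end{proposition}
\begin{proof}
If $e=C$ this holds in every system by (B5). Otherwise $\Gamma$ is the direct sum of $\Gamma_0=\bigoplus_{i\notin C\setminus e}W_i$ and the members of $\bV$. Define a new action on $(X^\bV,\mu^\bV)$ as follows. The group $\Gamma_0$ acts diagonally. For $i\in C\setminus e$, an element $v\in W_{ji}$ acts by $T^v$ on the coordinates with $\omega_i=0$ and fixes the others. This action preserves $\mu^\bV$, and the zeroth coordinate makes it an extension $X^*$ of $X$.

Let $f\in L^\infty(\sI_e)$ with $|f|\le1$, and let $D$ be the dual function for $W_j^s$ on $X^*$ with all entries $f^\bV$. Then $D$ is $\sI_e\cap\sN_j$-measurable, and $f(x_\omega)$ is $\sI_{e\cup\{i\}}$-measurable when $\omega_i=1$. Hence
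\[
\sn{f}_{\bV,W_j^s}^{2^{|\bV|+s}}=\int f(x_0)\,D\prod_{\omega\ne0}f(x_\omega)\intd\mu^\bV\le\|\ce{f}{\sG_e(X^*)}\|_1.
\]
Iterate the construction, using each pair $(e,j)$ infinitely often, and let $X_\infty$ be the inverse limit. The inequality, with $X_\infty$ in place of $X^*$, holds for every such $f$ that comes from a finite stage. By martingale convergence it holds for every such $f$ on $X_\infty$.
\end{proof}

Call a system with this property \emph{prepared}. For $1\le r\le k+1$ put $\sA_0^r=\sB$ and
\[
\sA_i^r=\sN_i\vee\bigvee\{\sI_e:i\in e,\ |e|\ge r\}\qquad(1\le i\le k).
\]
Thus $\sA_i^1=\sB$ and $\sA_i^{k+1}=\sN_i$, and $\sG_e\subset\sA_i^{|e|+1}$ for $i\in e$.

\begin{lemma}\label{lem:faces}
Assume $S(t)$. Let the system be prepared and let $p_1,\dots,p_k$ be reduced, with classes of size at most $t$. Take $g_i\in L^\infty(\sA_i^{r+1})$ for $0\le i\le k$, and $f_e\in L^\infty(\sI_e)$ for each face of size $r$. Then the sequence
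\[
\int g_0\prod_{i=1}^kT_i^{p_i(n)}g_i\prod_{|e|=r}T_e^{p_e(n)}f_e\intd\mu
\]
changes by a null sequence when every $f_e$ is replaced by $\ce{f_e}{\sG_e}$.
\end{lemma}
\begin{proof}
It suffices to show that the sequence is null if $\ce{f_e}{\sG_e}=0$ for one face $e$. Approximating one function in $L^1$ approximates the sequence uniformly. So we may assume that each $g_i$ with $i\in e$ is the product of a dual function $D_i$ for some $W_i^{s_i}$ and of $\sI_{e'}$-measurable functions with $i\in e'$ and $|e'|>r$. Every face $e'\ne e$ of size at least $r$ has an index outside $e$, and we attach its functions to that index. Only $f_e$ and the $D_i$ now remain at the indices in $e$.

Fix $j\in e$. For each $i\in e$, expand $T_i^{p_i(n)}D_i$ as a limit, over new variables $h_i\in\OO^{s_i}$, of a product with iterates $T_i^{p_i(n)+\omega\cdot h_i}$, $\omega\ne0$. Our sequence becomes $\clim_hc(n,h)$, where $c$ has the form \eqref{eq:corr} for the family consisting of $p_j$, the $p_i$ with $i\notin e$, and the $p_i(n)+\omega\cdot h_i$. This family is reduced. In it the class of $j$ is $\{j\}\cup(C\setminus e)$, where $C$ is the original class. By $S(t)$ and Proposition~\ref{prop:ext}, $c$ is null. Hence so is $\clim_hc(n,h)$.
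\end{proof}

\begin{proposition}\label{prop:approx}
Assume $S(t)$ and fix a partition into classes of size at most $t$. Given bounded $f_0,\dots,f_k$ on a prepared system and $\epsilon>0$, there is a measurable, uniformly bounded family of nilsequences $\varphi_x$ on $\Gamma$ with the following property. For every reduced family with these classes, \eqref{eq:corr} is uniformly within $\epsilon$ of the sum of a null sequence and $\int\varphi_x(p_1(n),\dots,p_k(n))\intd\mu(x)$.
\end{proposition}
\begin{proof}
We prove this for $f_i\in L^\infty(\sA_i^r)$ by downward induction on $r$. The conclusion is preserved by linear combinations, and by $L^1$ limits in one function at a time. For $r=k+1$ we may therefore take $f_1,\dots,f_k$ to be dual functions and apply Lemma~\ref{lem:dualnil}. For smaller $r$ we may take $f_i$ to be the product of an $\sA_i^{r+1}$-measurable function and of $\sI_e$-measurable functions with $i\in e$ and $|e|=r$. Lemma~\ref{lem:faces} then reduces to the case $r+1$, and the new functions do not depend on the polynomials.
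\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}, assuming $S(k)$]
Take a single class and pass to a prepared extension. Apply Proposition~\ref{prop:approx} to $k$ copies of $P(n)$, and also to $k$ copies of $P(n)+N!\,u$. Lemma~\ref{lem:equi} for $u\mapsto\varphi_x(u,\dots,u)$ and dominated convergence give
\[
\limsup_{N\to\infty}\Big|\clim_nc(P(n))-\clim_{n,u}c(P(n)+N!\,u)\Big|\le2\epsilon.\qedhere
\]
\end{proof}

In particular, for $c$ as in Theorem~\ref{thm:formula}, $S(k)$ implies that
\begin{equation}\label{eq:transfer}
c\ge0\ \text{ and }\ \clim_nc(P(n))>0\quad\Longrightarrow\quad\clim_uc(u)>0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:control}]
The assertion $S(0)$ is empty. Assume $S(t)$ and let $|C|=t+1$. Fix the $f_i$ with $i\ne j$. There is a bounded function $F$ such that the mean of \eqref{eq:corr} is $\int f_jF\intd\mu$ for all bounded $f_j$. We will show that $F$ is $\sZ_{\bR,W_j^s}$-measurable for some $s$. The theorem follows on applying this to the functions $f_i\otimes f_i$ on $X\times X$ and using (B2).

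Put $q_0=0$ and $q_i=\iota_ip_i$, and let $i\in C$. By \eqref{eq:dominant}, $V(q_i)$ has finite index in $W_i$, and $V(q_i-q_l)$ has finite index in $W_{il}$ for $l\in C$. For $l\notin C\cup\{0\}$, the group $V(q_i-q_l)$ has finite index in $W_i+W_l$. Indeed, a non-zero rational functional on $W_i+W_l$ takes $q_i-q_l$ to the trace of a non-trivial $L$-linear combination of $p_i$ and $p_l$, and this is non-constant by \eqref{eq:dominant}.

Let $e$ be any face containing $j$. By Theorem~\ref{thm:cut}, (B2) and (B3), there is a list $\bC_e$ with members among
\begin{equation}\label{eq:cross}
W_i\quad(i\in e),\qquad W_{il}\quad(i\in e,\ l\in C\setminus e)
\end{equation}
such that $\int f_jF\intd\mu\ne0$ implies $\clim_nc(p_j(n))>0$, where
\[
c(u)=\int\prod_{i\in e}T_i^uf_i^{\bC_e}\intd\mu^{\bC_e}=\sn{\textstyle\prod_{i\in e}T_i^uf_i}_{\bC_e}^{2^{|\bC_e|}}\ge0.
\]
After composing with $T_j^{-u}$, this correlation involves only $|e|-1\le t$ actions. So \eqref{eq:transfer} gives $\clim_uc(u)>0$. Apply \eqref{eq:step} once for each $i\in e\setminus\{j\}$, with $r=\iota_i$. The outcome is that $f_j$ has positive seminorm for the list formed by $\bC_e$ and the $W_{ji}$ with $i\in e\setminus\{j\}$. Hence $\sn{f_j}_{\bR,\bC_e}>0$. As $f_j$ was arbitrary, $F$ is $\sZ_{\bR,\bC_e}$-measurable.

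If $C=\{j\}$ we are done. Otherwise, by Proposition~\ref{prop:concat}, $F$ is $\sZ_{\bR,\bV}$-measurable, where each member of $\bV$ has the form $V=\sum_{e\ni j}V_e$ with $V_e$ in $\bC_e$. It remains to check that $W_j\subset V$. Consider the face $e=\{i\in C:W_{ji}\subset V\}$, which contains $j$. The group $V_e$ cannot be one of the $W_{il}$ in \eqref{eq:cross}, since then $W_{jl}\subset W_{ji}+W_{il}\subset V$ with $l\notin e$. So $V_e=W_i$ for some $i\in e$, and $W_j\subset W_{ji}+W_i\subset V$.
\end{proof}

Theorem~\ref{thm:formula}, Lemma~\ref{lem:faces} and Proposition~\ref{prop:approx} now hold unconditionally.

\section{Recurrence for the Host--Kra factors}\label{sec:nilrec}

Here we prove recurrence for sets in the factors $\sN_i$. As in \cite{FS}, we climb a tower of extensions in the manner of \cite{FKa}, carrying along a nilsequence weight that varies with the point. Our Lemmas~\ref{lem:integral} and \ref{lem:tame} take the place of the decomposition theorem and the nil-Bohr returns theorem of \cite{FS}.

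\begin{theorem}\label{thm:nilrec}
Let $p_1,\dots,p_k\in\OO[x_1,\dots,x_d]$ be jointly intersective. If $B_0\in\sB$ and $B_i\in\sN_i$ satisfy $\mu(B_0\cap\cdots\cap B_k)>0$, then
\[
\clim_n\int1_{B_0}\prod_{i=1}^kT_i^{p_i(n)}1_{B_i}\intd\mu>0.
\]
\end{theorem}

Given a factor $\sY$, let $(\mu_y)_{y\in X}$ be the disintegration of $\mu$ over it. For $\phi\in L^\infty(\sN_i)$ write $\phi_x(u)=\phi(T_i^ux)$. Call $\phi$ \emph{$i$-tame over $\sY$} if, for almost every $y$, some norm-separable set of nilsequences contains $\phi_x$ for $\mu_y$-almost every $x$. Such functions form an algebra. For each of them
\begin{equation}\label{eq:delta}
\Delta_y(u)=\int|T_i^u\phi-\phi|\intd\mu_y
\end{equation}
is a Bochner integral of nilsequences. It is therefore a nilsequence, and $\Delta_y(0)=0$.

\begin{lemma}\label{lem:tame}
Let $\sY\subset\sX$ be factors, and suppose that $s=1$ or $\sX\cap\sZ_{W_i^{s-1}}\subset\sY$. Every dual function $\phi$ for $W_i^s$ with $\sX$-measurable entries is $i$-tame over $\sY$.
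\end{lemma}
\begin{proof}
If $s=1$ then each $\phi_x$ is constant. Otherwise the functions $D_u$ in the expansion \eqref{eq:dual} of $\phi$ are $\sY$-measurable. Fix $\epsilon>0$. Since \eqref{eq:dual} converges along every F\o lner sequence, there is a finite $\Phi\subset W_i$ with
\[
\Big\|T^v\phi-\frac1{|\Phi|}\sum_{u\in\Phi}T^ug\cdot T^vD_{u-v}\Big\|_1\le\epsilon\qquad\text{for all }v\in W_i.
\]
Choose a finite partition $\mathcal{P}$ on whose cells each $T^ug$, $u\in\Phi$, varies by at most $\epsilon$. Let $\kappa$ be the relatively independent square of $\mu$ over $\sY\vee\mathcal{P}$. Then $\int|\phi(T^vx)-\phi(T^vx')|\intd\kappa\le3\epsilon$ for every $v$. By Lemma~\ref{lem:dualnil} we may average over $v$ to get $\int\rho(\phi_x,\phi_{x'})\intd\kappa\le3\epsilon$.

Choosing one point $x'$ in each cell of each fiber, we find for almost every $y$ a finite set $S_y$ of nilsequences with $\int\rho(\phi_x,S_y)\intd\mu_y(x)\le\eta(y)$, where $\int\eta\intd\mu\le3\epsilon$. Let $\epsilon$ run through a summable sequence. For almost every $y$ we obtain a countable set whose $\rho$-closure contains $\mu_y$-almost every $\phi_x$. Now apply Lemma~\ref{lem:separable}.
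\end{proof}

\begin{lemma}\label{lem:next}
For every factor $\sY\ne\sB$ there is a factor $\sX\supsetneq\sY$ such that, for each $i$, every function in $L^2(\sX\cap\sN_i)$ is an $L^2$ limit of functions that are $i$-tame over $\sY$.
\end{lemma}
\begin{proof}
We construct $\sB=\sX_0\supset\cdots\supset\sX_k\supsetneq\sY$ so that $\sX_i$ has the required property for the index $i$, and then take $\sX=\sX_k$. Dual functions for $W_i^s$ with $\sY$-measurable entries are $i$-tame by Lemma~\ref{lem:dualnil}. As $s$ varies they span a dense subspace of $L^2(\sY\cap\sN_i)$. So if $\sX_{i-1}\cap\sN_i\subset\sY$, we can take $\sX_i=\sX_{i-1}$.

Otherwise let $s$ be least with $\sZ=\sX_{i-1}\cap\sZ_{W_i^s}\not\subset\sY$, and put $\sX_i=\sY\vee\sZ$. By Lemma~\ref{lem:tame} and (B5), the products $g\phi$ with $g\in L^\infty(\sY)$ and $i$-tame $\phi\in L^\infty(\sZ)$ span a dense subspace of $L^2(\sX_i)$. The conditional expectation of $g\phi$ on $\sN_i$ is $\ce{g}{\sY\cap\sN_i}\phi$, which is a limit of $i$-tame functions.
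\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nilrec}]
Put $p=(p_1,\dots,p_k)$. By (N3), the sets $\{n:|\psi(p(n))-\psi(0)|<\epsilon\}$, for nilsequences $\psi$ on $\Gamma$ and $\epsilon>0$, have the finite intersection property. Fix an ultrafilter $\uq$ containing all of them.

A \emph{datum} for a factor $\sX$ consists of sets $B_0\in\sX$ and $B_i\in\sX\cap\sN_i$ with $B_0\subset B_i$ and $\mu(B_0)>0$, together with an $\sX$-measurable family of nilsequences $w_x:\OO^d\to[0,1]$ such that $w_x(\uq)=1$ for all $x\in B_0$ outside a null set. Call $\sX$ \emph{good} if, for every datum, the averages of
\[
I(n)=\int_{B_0}w_x(n)\prod_i1_{B_i}(T_i^{p_i(n)}x)\intd\mu(x)
\]
along a fixed F\o lner sequence have positive upper limit. It suffices to show that $\sB$ is good. The trivial factor is good by (N1). By Zorn's lemma we need only prove that $\sX$ is good in two cases: when it is the join of a chain of good factors, and when Lemma~\ref{lem:next} produces it from a good factor.

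Fix a datum for $\sX$. Using Lemma~\ref{lem:ipr} and shrinking $B_0$, we may assume that there is one $r$ such that $w_x$ is $r$-recurrent for all $x\in B_0$, and that $w_x=0$ off $B_0$. We claim that there are $\delta>0$, a good factor $\sY$, and a datum $(E_0,\dots,E_k,v)$ for $\sY$ such that, for almost every $y\in E_0$,
\begin{enumerate}
\item[(i)] $2^{-r-1}\mu_y(B_0)\ge\delta$;
\item[(ii)] $\mu_y(B_0\setminus T_i^{-p_i(n)}B_i)\le\delta/4k$ whenever $T_i^{p_i(n)}y\in E_i$ and $v_y(n)>0$.
\end{enumerate}

In the case of a chain, put $\delta=2^{-r-2}$, $v=1$ and $E_i=\{y:\mu_y(B_i)>1-\delta/4k\}$ for $0\le i\le k$. Choose $\sY$ in the chain so that $\mu(E_0)>0$. We have $E_i\in\sY\cap\sN_i$ for $i\ge1$ by (B5), and (i) and (ii) follow from the definitions.

In the other case let $\sY$ be the given good factor, and put $\delta=2^{-r-2}\mu(B_0)$ and $\epsilon=\delta/12k$. The set $E=\{y:\mu_y(B_0)\ge\mu(B_0)/2\}$ has positive measure. Choose $i$-tame functions $\phi_i$ so close to $1_{B_i}$ that the sets
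\[
E_i=\Big\{y:\int|1_{B_i}-\phi_i|\intd\mu_y<\epsilon\Big\}\in\sY\cap\sN_i
\]
leave $E_0=E\cap E_1\cap\cdots\cap E_k$ with positive measure. Define $\Delta_{i,y}$ from $\phi_i$ by \eqref{eq:delta}, and put
\[
v_y(n)=\prod_i\big(1-\Delta_{i,y}(p_i(n))/\epsilon\big)_+.
\]
Then $v_y(\uq)=1$ by the choice of $\uq$. The triangle inequality bounds the measure in (ii) by $3\epsilon$. This proves the claim.

By (N2) we can write $\int w_x\intd\mu_y(x)=\Psi_y+\eta_y$, with $\Psi_y$ a nilsequence and $\eta_y$ null. Both are $\sY$-measurable by \eqref{eq:borel}. Lemma~\ref{lem:integral} and (i) give $\Psi_y(\uq)\ge\delta$ almost everywhere on $E_0$. Take a continuous $\chi:\R\to[0,1]$ that vanishes on $(-\infty,\delta/2]$ and equals $1$ on $[\delta,\infty)$. With $w'_y=v_y\cdot\chi(\Psi_y)$, the tuple $(E_0,\dots,E_k,w')$ is a datum for $\sY$; let $I'(n)$ be its integral.

Wherever the integrand of $I'(n)$ is non-zero, (ii) shows that the conditional expectation on $\sY$ of the integrand of $I(n)$ is at least $\Psi_y(n)+\eta_y(n)-\delta/4\ge\delta/4-|\eta_y(n)|$. Therefore
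\[
I(n)\ge\frac\delta4I'(n)-\int|\eta_y(n)|\intd\mu(y).
\]
The last term is null and $\sY$ is good, so $\sX$ is good.
\end{proof}

\section{Multiple recurrence for commuting actions}\label{sec:rec}

It remains to pass from the factors $\sN_i$ to $\sB$. The next proof adapts the removal argument of \cite{Tao,Aus}.

\begin{proposition}\label{prop:removal}
Let $p_1,\dots,p_k$ be reduced and jointly intersective, and let the system be prepared. Let $\lambda$ be the measure \eqref{eq:joining} on $X^{k+1}$ for the maps $0,\iota_1p_1,\dots,\iota_kp_k$. If $\mu(A_0\cap\cdots\cap A_k)>0$, then $\lambda(A_0\times\cdots\times A_k)>0$.
\end{proposition}
\begin{proof}
We prove this for $A_i\in\sA_i^r$ by downward induction on $r$. The case $r=k+1$ is Theorem~\ref{thm:nilrec}. Assume the case $r+1$, and let $e$ range over the faces of size $r$.

For $f\in L^\infty(\sI_e)$, the functions $f(x_i)$ with $i\in e$ agree $\lambda$-almost everywhere; denote them by $f^\dagger$. Put $\mathscr{L}=\bigotimes_{i=0}^k\sA_i^{r+1}$. Lemma~\ref{lem:faces} says that, with respect to $\lambda$,
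\begin{equation}\label{eq:indep}
\mathbb{E}\Big(\prod_ef_e^\dagger\Bigm|\mathscr{L}\Big)=\prod_e\ce{f_e}{\sG_e}^\dagger.
\end{equation}
Let $j\ge1$ and $g\in L^\infty(\sA_j^r)$. If $H$ is a bounded $\mathscr{L}$-measurable function times a product $\prod_{e\not\ni j}f_e^\dagger$, then
\begin{equation}\label{eq:vertex}
\int g(x_j)H\intd\lambda=\int\ce{g}{\sA_j^{r+1}}(x_j)H\intd\lambda.
\end{equation}
To see this, it is enough to take $g=g'\prod_{e\ni j}f_e$ with $g'\in L^\infty(\sA_j^{r+1})$. By \eqref{eq:indep}, the left side is unchanged when $g$ is replaced by $g'\prod_{e\ni j}\ce{f_e}{\sG_e}$. Taking $H$ to be an $\sA_j^{r+1}$-measurable function of $x_j$ identifies this replacement as $\ce{g}{\sA_j^{r+1}}$.

Choose finite partitions $\mathcal{P}_e\subset\sI_e$, and for $j\ge1$ put
\[
\sA_j'=\sA_j^{r+1}\vee\bigvee_{e\ni j}\mathcal{P}_e,\qquad A_j'=\{\ce{1_{A_j}}{\sA_j'}>1-1/2k\}.
\]
By martingale convergence we can take the partitions fine enough, and then choose cells $K_e\in\mathcal{P}_e$, so that $A=A_0\cap\bigcap_jA_j'\cap\bigcap_eK_e$ has positive measure. Write $K^j=\bigcap_{e\ni j}K_e$ and pick $A_j''\in\sA_j^{r+1}$ with $A_j''\cap K^j=A_j'\cap K^j$. Put $E=A_0\times\prod_j(A_j''\cap K^j)$. By \eqref{eq:indep},
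\[
\lambda(E)=\int1_{A_0}(x_0)\prod_j1_{A_j''}(x_j)\prod_e\ce{1_{K_e}}{\sG_e}^\dagger\intd\lambda.
\]
The sets $A_j''\cap\bigcap_{e\ni j}\{\ce{1_{K_e}}{\sG_e}>0\}$ belong to $\sA_j^{r+1}$ and contain almost all of $A$. So $\lambda(E)>0$ by the inductive hypothesis.

Finally, apply \eqref{eq:vertex} with
\[
g=\big(1_{X\setminus A_j}-1/2k\big)1_{A_j'\cap K^j},\qquad H=1_{A_0}(x_0)\prod_i1_{A_i''}(x_i)\prod_{e\not\ni j}1_{K_e}^\dagger.
\]
Since $\ce{g}{\sA_j'}\le0$, we get $\lambda(E\cap\{x_j\notin A_j\})\le\lambda(E)/2k$. Summing over $j$ gives $\lambda(A_0\times\cdots\times A_k)\ge\lambda(E)/2>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first pass to a reduced family. By compactness the $p_i$ have a common zero $\zeta\in\widehat\OO^d$, where $\widehat\OO=\varprojlim\OO/N\OO$. So no $L$-linear combination of them is a non-zero constant. Discard the zero polynomials. The others are non-constant, and $1,p_i,p_j$ are dependent only when $p_i$ and $p_j$ are proportional.

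Choose a representative in $\OO[x_1,\dots,x_d]$ of each proportionality class, and let $\tilde p_i$ be the one for $p_i$. There are an integer $N\ge1$ and $c_i\in\OO$ with $p_i=c_i\tilde p_i/N$. Write $\zeta=b+N\zeta'$ with $b\in\OO^d$ and $\zeta'\in\widehat\OO^d$. The polynomials $p_i'(n)=\tilde p_i(b+Nn)/N$ have coefficients in $\OO$ and vanish at $\zeta'$. They form a reduced, jointly intersective family, and $p_i(b+Nn)=c_ip_i'(n)$. An $\ip^*$ subset of a finite-index subgroup is $\ip^*$ in the whole group, so all three conclusions pass from the coset $b+N\OO^d$ to $\OO^d$. Replacing $T_i^u$ by $T_i^{-c_iu}$ and passing to an extension, we may assume that the family is reduced, the system is prepared, and $a$ is the sequence \eqref{eq:corr} with every $f_i=1_B$.

Proposition~\ref{prop:removal} gives $\clim a>0$. By Proposition~\ref{prop:approx} and (N2), $a=\psi+\eta$ with $\psi$ a nilsequence and $\eta$ null. (For one integer variable, such a decomposition is proved for all polynomial correlations in \cite{AH}.) Choose $n_0$ with $\psi(n_0)=3c>0$. The set $\{\psi\ge2c\}-n_0$ is $\ip^*$ by Lemma~\ref{lem:ipr}, and $\{|\eta|>c\}$ has upper Banach density zero. Hence $\{a\ge c\}$ is $\aip^*_+$.

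For the last assertion, choose $n_1$ with $a(n_1)>0$ and put $B'=B\cap\bigcap_iT_i^{-p_i(n_1)}B$. Then
\[
a(n_1+n)\ge\mu\Big(B'\cap\bigcap_iT_i^{p_i(n_1)-p_i(n_1+n)}B'\Big).
\]
These exponents vanish at $n=0$. By the IP polynomial Szemer\'edi theorem \cite{BM}, the right side is positive for an $\ip^*$ set of $n$.
\end{proof}

\begin{thebibliography}{DKKST}

\bibitem[AH]{AH} J.~Andreevski and F.~Hern\'andez, \emph{On the structure of polynomial multicorrelation sequences arising from nilpotent actions}, arXiv:2610.22076.

\bibitem[Aus]{Aus} T.~Austin, \emph{Deducing the multidimensional Szemer\'edi theorem from an infinitary removal lemma}, J. Anal. Math. 111 (2010).

\bibitem[Ber]{Ber} V.~Bergelson, \emph{Weakly mixing PET}, Ergodic Theory Dynam. Systems 7 (1987).

\bibitem[BL96]{BL96} V.~Bergelson and A.~Leibman, \emph{Polynomial extensions of van der Waerden's and Szemer\'edi's theorems}, J. Amer. Math. Soc. 9 (1996).

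\bibitem[BL15]{B15dummy}\label{bib:cubic} \makeatletter\global\@namedef{b@BL15}{BL15}\immediate\write\@auxout{\string\bibcite{BL15}{BL15}}\makeatother V.~Bergelson and A.~Leibman, \emph{Cubic averages and large intersections}, Contemp. Math. 631 (2015).

\bibitem[BL18]{BL18} V.~Bergelson and A.~Leibman, \emph{$\ip_r^*$-recurrence and nilsystems}, Adv. Math. 339 (2018).

\bibitem[BLL]{BLL} V.~Bergelson, A.~Leibman and E.~Lesigne, \emph{Intersective polynomials and the polynomial Szemer\'edi theorem}, Adv. Math. 219 (2008).

\bibitem[BM]{BM} V.~Bergelson and R.~McCutcheon, \emph{An ergodic IP polynomial Szemer\'edi theorem}, Mem. Amer. Math. Soc. 146 (2000).

\bibitem[BR]{BR} V.~Bergelson and D.~Robertson, \emph{Polynomial multiple recurrence over rings of integers}, arXiv:1409.7569.

\bibitem[CFH]{CFH} Q.~Chu, N.~Frantzikinakis and B.~Host, \emph{Ergodic averages of commuting transformations with distinct degree polynomial iterates}, Proc. Lond. Math. Soc. 102 (2011).

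\bibitem[DFKS]{DFKS} S.~Donoso, A.~Ferr\'e Moragues, A.~Koutsogiannis and W.~Sun, \emph{Decomposition of multicorrelation sequences and joint ergodicity}, Ergodic Theory Dynam. Systems 44 (2024).

\bibitem[DKKST]{DKKST} S.~Donoso, A.~Koutsogiannis, B.~Kuca, W.~Sun and K.~Tsinas, \emph{Resolving the joint ergodicity problem for Hardy sequences}, preprint (2025).

\bibitem[Fra]{Fra} N.~Frantzikinakis, \emph{Multiple ergodic averages for three polynomials and applications}, Trans. Amer. Math. Soc. 360 (2008).

\bibitem[FKr]{FKr} N.~Frantzikinakis and B.~Kra, \emph{Polynomial averages converge to the product of integrals}, Israel J. Math. 148 (2005).

\bibitem[FKu1]{FKu1} N.~Frantzikinakis and B.~Kuca, \emph{Joint ergodicity for commuting transformations and applications to polynomial sequences}, Invent. Math. 239 (2025).

\bibitem[FKu2]{FKu2} N.~Frantzikinakis and B.~Kuca, \emph{Ergodic averages for sparse corners}, preprint (2025).

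\bibitem[FS]{FS} N.~Frantzikinakis and D.~Sclosa, \emph{Multidimensional Szemer\'edi theorem for pairwise independent jointly intersective polynomials}, arXiv:2610.18657.

\bibitem[FKa]{FKa} H.~Furstenberg and Y.~Katznelson, \emph{An ergodic Szemer\'edi theorem for commuting transformations}, J. Anal. Math. 34 (1978).

\bibitem[Gri]{Gri} J.~T.~Griesmer, \emph{Ergodic averages, correlation sequences, and sumsets}, Ph.D. thesis, The Ohio State University (2009).

\bibitem[Host]{Host} B.~Host, \emph{Ergodic seminorms for commuting transformations and applications}, Studia Math. 195 (2009).

\bibitem[HK]{HK} B.~Host and B.~Kra, \emph{Nilpotent structures in ergodic theory}, Amer. Math. Soc. (2018).

\bibitem[Kuc]{Kuc} B.~Kuca, \emph{Joint ergodicity -- 40 years on}, arXiv:2603.18974.

\bibitem[Lei05]{Lei05} A.~Leibman, \emph{Pointwise convergence of ergodic averages for polynomial actions of $\Z^d$ by translations on a nilmanifold}, Ergodic Theory Dynam. Systems 25 (2005).

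\bibitem[Lei15]{Lei15} A.~Leibman, \emph{Nilsequences, null-sequences, and multiple correlation sequences}, Ergodic Theory Dynam. Systems 35 (2015).

\bibitem[Len]{Len} J.~Leng, \emph{Structured extensions and multi-correlation sequences}, arXiv:2504.07038.

\bibitem[Tao]{Tao} T.~Tao, \emph{A correspondence principle between (hyper)graph theory and probability theory, and the (hyper)graph removal lemma}, J. Anal. Math. 103 (2007).

\bibitem[TZ]{TZ} T.~Tao and T.~Ziegler, \emph{Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors}, Discrete Anal. (2016).

\bibitem[Wal]{Wal} M.~Walsh, \emph{Norm convergence of nilpotent ergodic averages}, Ann. of Math. 175 (2012).

\bibitem[ZK]{ZK} P.~Zorin-Kranich, \emph{Norm convergence of multiple ergodic averages on amenable groups}, J. Anal. Math. 130 (2016).

\end{thebibliography}

\end{document}
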